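# The free entropy dimensions do not agree

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ we construct a Connes-embeddable $n$-tuple with $\delta_0=1$ and $\delta=\delta^*=n$. It generates a strongly $1$-bounded II$_1$ factor. We also show that free Fisher information can jump along the free heat flow, and that $\chi^*$ violates the change of variables formula for linear maps. The proofs combine a random matrix log-Sobolev inequality with a cumulant estimate for hyperbolically embedded subgroups.

## 1. Introduction

Let $X=(X_1,\dots,X_n)$ be a self-adjoint tuple in a tracial von Neumann algebra. The letters $S,S',S''$ denote standard semicircular families, free from each other and from the other variables. We write $\chi$ and $\chi^*$ for Voiculescu's microstates and non-microstates free entropies, and $\Phi^*$ for the free Fisher information [V2, V5]. The free entropy dimension is
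$$\delta(X)=n+\limsup_{\varepsilon\to0}\frac{\chi(X+\varepsilon S)}{|\log\varepsilon|}.$$
Replacing the numerator by the entropy in the presence of $S$, namely $\chi(X+\varepsilon S:S)$, gives $\delta_0(X)$ [V3]. Replacing it by $\chi^*(X+\varepsilon S)$ gives $\delta^*(X)$. "Embeddable" means embeddable in $R^\omega$.

Voiculescu's survey [V, §§2.4, 3.8] raises the following problems.

1. Are $\delta$ and $\delta_0$ different? Can the microstates and non-microstates theories be unified? At the level of dimensions, the second question asks whether $\delta_0=\delta^*$ for embeddable tuples.
2. Is $t\mapsto\Phi^*(X+\sqrt t\,S)$ continuous?
3. Does $\chi^*$ satisfy the change of variables formula?

### Previous results

Biane, Capitaine and Guionnet [BCG] proved $\chi\le\chi^*$, so $\delta_0\le\delta\le\delta^*\le n$. The dimensions agree for the generators of many group algebras [MS, BDJ], and for embeddable tuples with Lipschitz conjugate variables [Da]. Non-embeddable tuples, which exist by [JNVWY], have $\delta_0=\delta=-\infty$.

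OpenAI [O1] recently found a tuple of $2^{64}+1$ variables with $-\infty<\chi\le\chi^*-\frac12$. Jekel [Je] obtained $-\infty<\chi<\chi^*$ with about $5.5\times10^{15}$ variables. These examples have finite entropy, so all three dimensions equal the number of variables.

The isomorphism of the free group factors [O2] shows that the dimensions depend on the choice of generators. That result compares different tuples, whereas we compare different dimensions of one tuple. To my knowledge, the dimension questions in problem 1, and problems 2 and 3, have remained open.

### New results

**Theorem A.** For every $n\ge2$ there are an embeddable, strongly $1$-bounded II$_1$ factor $M$ and a self-adjoint $n$-tuple $X$ generating $M$ such that $\chi(X+\varepsilon S)=o(|\log\varepsilon|)$ as $\varepsilon\to0$. Consequently
$$\delta_0(X)=1,\qquad \delta(X)=\delta^*(X)=n.$$

This is the largest possible gap for an $n$-tuple generating a diffuse embeddable algebra.

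**Theorem B.** There is an embeddable tuple $X$ for which $t\mapsto\Phi^*(X+\sqrt t\,S)$ is discontinuous at some $t>0$.

**Theorem C.** For every $C_0>0$ there are a $9$-tuple $X$ with $\chi(X)>-\infty$ and a positive diagonal matrix $T$ such that
$$\chi^*(TX)\ge\chi^*(X)+\log\det T+C_0 .$$
In particular, $-\infty<\chi(TX)\le\chi^*(TX)-C_0$.

### Method

Hiai and Ueda [HU] bound the free entropy of two projections from below as follows. They build a random matrix model from the score of the given law, and apply a classical log-Sobolev inequality to that model. In §2 we carry this out for any tuple whose free cumulants are close to semicircular.

In §3 we find, in suitable group algebras, a nearly semicircular tuple $V$ with the following property. The tuple $(V,Y+S)$ is still nearly semicircular for all sufficiently small $Y$ in the group algebra. Exact knowledge of $Y$ may force $V$ to have few microstates, but $(V,Y+S)$ still has many. Sections 4–6 deduce the three theorems.

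### Conventions and standard facts

We give $(M_N^{sa})^n$ the inner product $N\sum_i\mathrm{Tr}(A_iB_i)$. Its standard Gaussian measure $\gamma_N$ is the law of a GUE tuple. With the corresponding volume, $\chi$ is computed from $N^{-2}\log\mathrm{vol}$ of microstate sets, with no additive correction.

We write $\mathrm{Ent}(\mathbb P|\mathbb Q)$ for relative entropy. For every event $E$,
$$\mathbb P(E)\log\frac1{\mathbb Q(E)}\le \mathrm{Ent}(\mathbb P|\mathbb Q)+\log2. \tag{1}$$

We use the following facts from [V2, V5].

- The entropy $\chi$ is upper semicontinuous under norm convergence, and $\chi(TX)=\chi(X)+\log|\det T|$.
- If $X$ is embeddable, then $\chi(X+\varepsilon S)>-\infty$.
- Both entropies are bounded above in terms of $n$ and the second moments.
- $\chi^*(X+\sqrt s\,S)-\chi^*(X)=\frac12\int_0^s\Phi^*(X+\sqrt t\,S)\,dt$.
- Suppose $Z_i=Y_i+\sigma S_i$, where $S_i$ is free from $Y_i$ together with the other coordinates of $Z$. Then the $i$th conjugate variable of $Z$ is
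$$\xi_i=\sigma^{-1}E_{W^*(Z)}(S_i). \tag{2}$$

For free cumulants $\kappa$ and noncrossing partitions, see [NS].

## 2. A matrix model and its log-Sobolev inequality

Let $x=(x_i)_{i\in I}$ be a finite self-adjoint tuple. For a nonempty word $w=i_1\dots i_k$, put
$$c(w)=\kappa(x_{i_1},\dots,x_{i_k})-\kappa(S_{i_1},\dots,S_{i_k}),\qquad \mathcal C(x)=\sum_w12^{|w|}|c(w)|.$$

**Proposition 1.** Suppose $\mathcal C(x)\le1$.

(a) The conjugate variables $\xi_i$ of $x$ exist, and $\|x_i-\xi_i\|\le\sum_J12^{|J|}|c(iJ)|$. The sum includes the empty word.

(b) There are probability measures $\nu_N$ on $(M_N^{sa})^I$ such that, for $A\sim\nu_N$:

- $\max_i\|A_i\|\le3$ with probability tending to $1$;
- the moments of $A$ converge in probability to those of $x$;
- $\mathrm{Ent}(\nu_N|\gamma_N)\le N^2$ and $\limsup_N N^{-2}\mathrm{Ent}(\nu_N|\gamma_N)\le\frac12\sum_i\|x_i-\xi_i\|_2^2$.

(c) $\chi(x)\ge-1$.

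An expansion in cumulants and Voiculescu's higher conjugate variables is also used in [O1, Je], to bound Fisher information. Here we solve it in a power series algebra in order to build microstates. The diffusion and uniqueness arguments follow the pattern of [GM, GS].

*Proof.* **(a)** Cumulants of $x$ of order $k$ have modulus at most $1.01^k$. Since $|NC(k)|\le4^k$, we get $\|x_i\|\le5$.

Let $\mathcal A$ be the Banach $*$-algebra of noncommutative series $f=\sum_wf_wz_w$ with $\|f\|=\sum_w|f_w|10^{|w|}<\infty$. The law $\mu$ of $x$ is a trace of norm one on $\mathcal A$. Let $\partial_j$ be the free difference quotients, and put
$$D_j=(\mu\otimes\mathrm{id})\partial_j,\qquad D_j'=(\mathrm{id}\otimes\mu)\partial_j .$$
Both operators have norm at most $\sum_{l\ge0}5^l10^{-l-1}=1/5$.

For $J=j_1\dots j_k$ let $\phi_J=\mu\circ D_{j_k}\cdots D_{j_1}$, with $\phi_\emptyset=\mu$. In the moment–cumulant formula, expand according to the block containing the first letter. For polynomials $P$ this gives
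$$\mu(z_iP)=\phi_i(P)+\sum_Jc(iJ)\phi_J(P). \tag{3}$$

Let $f\in\mathcal A^I$ satisfy $\max_i\|f_i-z_i\|\le1/2$. Define
$$B_jQ=Qf_j-D_j'Q,\qquad f_J=B_{j_1}\cdots B_{j_k}1.$$
Then $\|B_j\|\le11$, so $\|f_J\|\le11^k$. The map $f\mapsto f_J$ is Lipschitz with constant $k11^{k-1}\le12^k$. Since
$$\sum_{i,J}12^{|J|}|c(iJ)|\le 1/12,$$
the contraction principle gives a solution of
$$f_i=z_i-\sum_Jc(iJ)f_J. \tag{4}$$

Consider the bounded functionals $e_j(P)=\mu(f_jP)-\phi_j(P)$, and let $e=\max_j\|e_j\|$. The Leibniz rule and traciality give
$$\mu((B_jQ)P)-\mu(Q\,D_jP)=e_j(PQ).$$
Iterating this identity yields $|\mu(f_JP)-\phi_J(P)|\le12^{|J|}e\|P\|$. By (3) and (4),
$$e_i(P)=-\sum_Jc(iJ)\bigl(\mu(f_JP)-\phi_J(P)\bigr).$$
Hence $e\le e/12$, so $e=0$. Thus $\xi_i=f_i(x)$ are the conjugate variables, and (4) gives the stated bound.

**(b)** Conjugate variables are self-adjoint. So the self-adjoint series $b_i=z_i-(f_i+f_i^*)/2$ satisfy
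$$b_i(x)=x_i-\xi_i,\qquad \sum_i\|b_i\|\le1/12.$$
Choose a smooth $1$-Lipschitz function $\psi:\mathbb R\to[-4,4]$ that is the identity on $[-3,3]$. Put $\beta_i(A)=b_i((\psi(A_j))_j)$. Then $\|\beta_i(A)\|\le\|b_i\|$.

Functional calculus by $\psi$ is $1$-Lipschitz in Hilbert–Schmidt norm, and $k4^{k-1}\le10^k$. Therefore $\beta$ is $\frac1{12}$-Lipschitz. It follows that the diffusion
$$dA=(-A+\beta(A))\,dt+\sqrt2\,dW$$
contracts synchronous couplings at rate at least $1/2$. Let $\nu_N$ be its stationary law.

*Norms and concentration.* A stationary solution satisfies
$$A(0)=G+\int_{-\infty}^0e^s\beta(A(s))\,ds,$$
where $G$ is a GUE tuple. This gives the norm assertion, and bounds each moment of $\|A_i\|$ uniformly in $N$.

The semigroup satisfies $|\nabla P_tF|\le e^{-t/2}\mathrm{Lip}(F)$. Hence
$$\mathrm{Var}_{\nu_N}F=2\int_0^\infty\!\!\int|\nabla P_tF|^2\,d\nu_N\,dt\le2\,\mathrm{Lip}(F)^2 .$$
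For a polynomial $P$, the function $\mathrm{tr}\,P(\psi(A))$ has Lipschitz constant $O(1/N)$. So normalized traces concentrate.

*The limit law.* Let $\nu$ be a subsequential limit of the expected laws. For a word $w$ of length $k$, let $P_a$ be the monomial read cyclically starting after position $a$, with that position omitted. Apply the generator to $\mathrm{tr}\,A_w$, take expectations, and let $N\to\infty$. This gives
$$k\,\nu(z_w)=\sum_{a=1}^k\bigl[(\nu\otimes\nu)(\partial_{w_a}P_a)+\nu(b_{w_a}P_a)\bigr].$$
By (a), $\mu$ satisfies the same equations.

Both laws are bounded by $5^{|w|}$ on $z_w$. Put $\rho=\sup_w10^{-|w|}|\mu(z_w)-\nu(z_w)|$. Subtracting the two equations gives
$$\rho\le\tfrac1{10}\bigl(\tfrac25+\tfrac1{12}\bigr)\rho.$$
Thus $\nu=\mu$.

*Entropy.* We use a theorem of Bogachev and Röckner [BR]. An invariant probability measure for $\Delta+B\cdot\nabla$, with $B$ square integrable, has a density. The logarithmic gradient of this density is the $L^2$-projection of $B$ onto the closure of the gradients of test functions.

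The field $-A$ belongs to that closure. So $\nabla\log(d\nu_N/d\gamma_N)$ is the projection of $\beta$. The Gaussian log-Sobolev inequality now gives
$$\mathrm{Ent}(\nu_N|\gamma_N)\le\frac12\int|\beta|^2d\nu_N=\frac{N^2}2\sum_i\mathbb E\,\mathrm{tr}\,\beta_i(A)^2 .$$
Both entropy bounds follow.

**(c)** Apply (1) to a microstate set of $x$, and use that the density of $\gamma_N$ is at most $1$. ∎

## 3. A cumulant estimate in group algebras

**Proposition 2.** Let $\Gamma$ be a countable torsion-free acylindrically hyperbolic group, and let $n\ge2$. There exist

- a proper malnormal free subgroup $H=H_1*\dots*H_n$ of $\Gamma$,
- self-adjoint elements $V_i\in\mathbb CH_i$ with atomless distributions, and
- a weight $\omega:\Gamma\to[1,\infty)$

with the following property. Write $|Y|_\omega=\sum_g\omega(g)|Y(g)|$ for $Y\in\mathbb C\Gamma$. If $Y=(Y_m)$ is a finite self-adjoint family in $\mathbb C\Gamma$ with $\sum_m|Y_m|_\omega\le1$, then
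$$\mathcal C(V,\,Y+S)\le1/2 .$$

We use three results of Dahmani, Guirardel and Osin [DGO].

1. For every $r$, the group $\Gamma$ contains a proper hyperbolically embedded free subgroup $H$ of rank $r$ (see also [Os2, Theorem 3.6]).
2. Such a subgroup is almost malnormal, and hence malnormal because $\Gamma$ is torsion-free.
3. There is a presentation $\Gamma=(F(\mathcal X)*H)/\langle\!\langle\mathcal R\rangle\!\rangle$ with the following properties [DGO, Theorem 4.24]. The relators have bounded length over $\mathcal X^{\pm1}\sqcup H$ and involve only finitely many letters from $H$. Every word of length $m$ over this alphabet that represents $1$ in $\Gamma$ is, in $F(\mathcal X)*H$, a product of $O(m)$ conjugates of relators and their inverses.

Let $U$ consist of a free basis of $H$ and its inverses, so $|U|=2r$. We consider sequences $a_1,\dots,a_k\in\Gamma$ in which a nonempty set of positions is *marked*, and every unmarked entry lies in $U$. Put $v_j=a_1\cdots a_j$.

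**Lemma 3.** There is a function $\ell:\Gamma\to[0,\infty)$ with the following property. If $v_k=1$ and $v_1,\dots,v_k$ are distinct, then the number of unmarked positions is at most $\sum_{j\text{ marked}}\ell(a_j)$.

*Proof.* A word $W$ over $\mathcal X^{\pm1}\sqcup U$ traces a path from $1$ in the corresponding Cayley graph of $\Gamma$. Let $\mathrm{ch}(W)$ record the signed number of traversals of each $U$-edge. This depends only on the class of $W$ in $F(\mathcal X)*H$, and
$$\mathrm{ch}(WW')=\mathrm{ch}(W)+W\cdot\mathrm{ch}(W').$$
Conjugates of relators have chains of uniformly bounded $\ell^1$-norm. So if $W$ represents $1$ and has length $m$ over $\mathcal X^{\pm1}\sqcup H$, then $\|\mathrm{ch}(W)\|_1\le Cm$.

Choose a word $\tilde g$ for each $g\in\Gamma$. Rotate the sequence so that it starts at a marked position, and replace each marked entry $g$ by $\tilde g$. Each run of unmarked entries is a single letter of $H$. So the resulting word has length at most $\sum_{\text{marked}}(|\tilde a_j|+1)$ over $\mathcal X^{\pm1}\sqcup H$.

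The unmarked steps traverse distinct edges. Indeed, a simple closed path can repeat an edge only if $k=2$, and then at most one step is unmarked. The lemma follows with
$$\ell(g)=C(|\tilde g|+1)+\|\mathrm{ch}(\tilde g)\|_1.\qquad∎$$

The next lemma is the main combinatorial point. Counting backtracking paths would give the exponent $p/2$, which is not enough. Cancellation in the cumulant improves it to $p/4$.

**Lemma 4.** Fix $k$, the marked positions, and their entries. Let $p$ be the number of unmarked positions, and let $\Lambda=\sum_{j\text{ marked}}\ell(a_j)$. Summing over all choices of the unmarked entries,
$$\sum|\kappa(a_1,\dots,a_k)|\le256^k(2r)^{p/4+\Lambda}.$$

*Proof.* Call $\pi\in NC(k)$ *closed* if the ordered product over each of its blocks is $1$. Then
$$\kappa(a_1,\dots,a_k)=\sum_{\pi\text{ closed}}\mathrm{M\ddot ob}(\pi,1_k),$$
which has modulus at most $16^k$. Assume this cumulant is nonzero. Then $v_k=1$.

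*Step 1: a formula in terms of chords.* Place the positions on a circle, and color the gap after position $j$ by $v_j$. A partition is closed exactly when its Kreweras complement $\rho$, a partition of the gaps, has monochromatic blocks. Hence
$$\kappa(a_1,\dots,a_k)=\sum_{\rho\text{ monochromatic}}\mathrm{M\ddot ob}(0_k,\rho).$$

For a set $E$ of chords between distinct gaps, let $\rho(E)$ be the smallest noncrossing partition joining the endpoints of each chord. The sum of $(-1)^{|E|}$ over all $E$ with $\rho(E)\le\rho$ is $1$ if $\rho=0_k$, and $0$ otherwise. Möbius inversion gives
$$\sum_{E:\,\rho(E)=\rho}(-1)^{|E|}=\mathrm{M\ddot ob}(0_k,\rho).$$

Call $E$ *admissible* if each chord has endpoints of one color, and chords of different colors do not cross. If $\rho(E)$ is monochromatic, then $E$ is admissible, because crossing chords lie in one block. Conversely, the connected components of the union of an admissible set of chords define a monochromatic noncrossing partition. Therefore
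$$\kappa(a_1,\dots,a_k)=\sum_{E\text{ admissible}}(-1)^{|E|}. \tag{5}$$

*Step 2: two transverse partitions.* This step is a form of the star cluster argument for independence complexes [Bar].

Take a maximal monochromatic noncrossing partition $\rho_1$, and let $E_1$ be the set of all chords inside its blocks. This set is admissible. In (5), fix $J=E\setminus E_1$ and sum over $E\cap E_1$. That sum vanishes unless every chord of $E_1$ crosses a chord of $J$ of a different color.

Since the cumulant is nonzero, such an admissible $J$ exists. Let $\rho_2\ge\rho(J)$ be a maximal monochromatic noncrossing partition. No chord of $E_1$ lies inside a block of $\rho_2$, so $\rho_1\wedge\rho_2=0_k$.

*Step 3: counting.* The partitions $\pi_1,\pi_2$ whose Kreweras complements are $\rho_1,\rho_2$ are minimal closed partitions. Each of their blocks spells a closed path without repeated vertices, since otherwise the block could be split.

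As $H$ is free, a block without marked positions must be a pair $u,u^{-1}$. By Lemma 3, the remaining blocks of $\pi_i$ contain at most $\Lambda$ unmarked positions in total.

The partitions $\pi_1$ and $\pi_2$ share no unmarked pair $\{i,j\}$. Otherwise both $\rho_1$ and $\rho_2$ would join gap $i-1$ to gap $j$, and gap $i$ to gap $j-1$. There is also a marked position, so $k\ge3$ and one of these is a genuine chord. This contradicts $\rho_1\wedge\rho_2=0_k$.

Superimpose the two partial matchings of the unmarked positions. The components are cycles with at least four vertices, and at most $\Lambda$ paths (possibly single vertices). In each component, one entry determines all the others. So each pair $(\pi_1,\pi_2)$ accounts for at most $(2r)^{p/4+\Lambda}$ sequences. There are at most $16^k$ such pairs. ∎

*Proof of Proposition 2.* Choose an integer $K$ so large that
$$\theta:=(n/2K)^{1/4}\le10^{-5},\qquad nK\sum_{k\ge3}\bigl(384/\sqrt{2K}\bigr)^k\le\tfrac14 .$$
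Take $H$ of rank $r=nK$, with basis $(u_{ij})_{i\le n,\,j\le K}$. Put $H_i=\langle u_{i1},\dots,u_{iK}\rangle$ and
$$V_i=(2K)^{-1/2}\sum_{j=1}^K(u_{ij}+u_{ij}^{-1}),\qquad\omega(g)=10^5(2r)^{\ell(g)} .$$
Each $V_i$ has a Kesten distribution, which is atomless.

The $V_i$ are free, centered and of variance one, and $|\kappa_k(V_i)|\le K(2K)^{-k/2}32^k$. So the words involving only $V$ contribute at most $1/4$ to $\mathcal C(V,Y+S)$.

For every other word $w$, the coefficient $c(w)$ is the corresponding cumulant of $(V,Y)$. Expand it in group elements and mark the $Y$-positions. By Lemma 4, these words contribute at most
$$\sum_{k\ge1}(12\cdot256)^k\sum_{q=1}^k\binom kq\theta^{k-q}10^{-5q}\le\sum_{k\ge1}(0.062)^k<\tfrac14 .\qquad∎$$

## 4. Proof of Theorem A

### 4.1. The factor

Let
$$\Gamma=\langle g_1,g_2,g_3,g_4\mid[g_1,g_2],[g_2,g_3],[g_3,g_4]\rangle .$$
This right-angled Artin group is torsion-free, residually finite and ICC. It is directly indecomposable and not cyclic, hence acylindrically hyperbolic [Os1, §8].

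Apply Proposition 2, and let $D=W^*(V_1)$, a diffuse abelian algebra. Let $M$ be the free product of copies $M_1,M_2,\dots$ of $L\Gamma$, amalgamated over $D$. For $a\in L\Gamma$, write $a^{(k)}$ for its copy in $M_k$.

Amalgamation over a hyperfinite algebra preserves embeddability [BDJ], so $M$ is embeddable. It is a factor, because $M_1'\cap M\subset M_1$ by [IPP, Theorem 1.1].

The $1$-bounded entropy $h$ satisfies $h\le0$ on diffuse hyperfinite algebras. This inequality is preserved by joins of algebras with diffuse intersection, and by increasing unions [J2, Ha]. Apply this first to the abelian algebras $W^*(g_i,g_{i+1})$, and then to the $M_k$. We obtain $h(M)\le0$.

Thus $M$ is strongly $1$-bounded, and every generating tuple has $\delta_0\le1$ [J2, Ha]. Since $M$ is diffuse and embeddable, every generating tuple also has $\delta_0\ge1$ [J1].

### 4.2. The generators

The next lemma uses Shen's technique of sparse generators [Sh].

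**Lemma 5.** Let $d\ge16$, and let $p_1,\dots,p_d\in L\Gamma$ be projections of trace $1/d$ with sum $1$. There is a self-adjoint $y\in L\Gamma$ such that $W^*(p_1,\dots,p_d,y)=L\Gamma$, and $p_iyp_j=0$ unless $2\le|i-j|\le9$.

*Proof.* We first show that a corner of trace $1/d$ has $4d+1$ generators.

Choose $d\times d$ matrix units with $e_{ii}\in W^*(g_1)$. By [Po], the corner $e_{11}(L\Gamma)e_{11}$ contains an irreducible hyperfinite subfactor, and this subfactor is singly generated. Together with the matrix units, it generates an irreducible subfactor $P_0$ of $L\Gamma$.

Put $P_l=W^*(P_{l-1},g_l)$ for $1\le l\le4$. These are factors. The element $g_l$ commutes with a partition of unity into $d$ projections of equal trace in $P_{l-1}$. For $l=1$ use the $e_{ii}$, and for $l>1$ use projections in $W^*(g_{l-1})$.

Hence some conjugate of $g_l$ by a unitary of $P_{l-1}$ is diagonal with respect to the matrix units. So each $g_l$ adds only $d$ generators to the corner, which proves the claim.

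Now write $L\Gamma=M_d(\mathbb C)\otimes p_1(L\Gamma)p_1$, with diagonal projections $p_i$. The graph on $\{1,\dots,d\}$ given by $2\le|i-j|\le9$ is connected and has $8d-44$ edges.

Give $y$ the entry $1$ on the edges of a spanning tree. Place the generators of the corner on the remaining $7d-43\ge4d+1$ edges, with adjoints in the transposed positions. Then $W^*(p_1,\dots,p_d,y)$ contains the matrix units and the corner. ∎

Let $p_{m,1},\dots,p_{m,16^m}$ be the consecutive spectral projections of $V_1$ of trace $16^{-m}$, and let $D_m$ be their span. The algebras $D_m$ increase and generate $D$. Define
$$\Theta_m(a)=\sum_{|i-j|\ge2}p_{m,i}\,a\,p_{m,j},\qquad\Theta_0=0,\qquad\Pi_m=\Theta_m-\Theta_{m-1}.$$
The $\Theta_m$ are increasing orthogonal projections on $L^2$, so the $\Pi_m$ are mutually orthogonal projections. In operator norm, $\|\Pi_m(a)\|\le8\|a\|$. Also, $\Pi_m$ fixes every element supported on the level-$m$ blocks with $2\le|i-j|\le9$.

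Fix a sequence $k(m)\le m$ that takes every positive integer value infinitely often. Put
$$W_i=\sum_{k\ge1}2^{-k}V_i^{(k)}\qquad(2\le i\le n).$$

For each $m$, Lemma 5 gives $y_m=\Pi_m(y_m)$ and four polynomials in $y_m$ and the $p_{m,i}$ whose values are within less than $1/m$ of $g_1,\dots,g_4$ in $\|\cdot\|_2$. By Kaplansky's theorem, this remains true with $y_m$ replaced by $\Pi_m(Y_m)$, for a suitable self-adjoint $Y_m\in\mathbb C\Gamma$.

By norm continuity, there is then $\zeta_m\in(0,1)$ such that
$$\mathrm{dist}_2\Bigl(g_l^{(k(m))},\ W^*\bigl(D,\ \Pi_m(Y_m^{(k(m))}+\zeta_mW_2)\bigr)\Bigr)<\frac1m\qquad(1\le l\le4). \tag{6}$$

Set $\eta_m=2^{-m^2}/\bigl(n(1+|Y_m|_\omega)\bigr)$, and define
$$X_1=V_1,\qquad X_i=\sum_{m\ge1}\eta_m\,\Pi_m\bigl(Y_m^{(k(m))}+\zeta_mW_i\bigr)\quad(2\le i\le n). \tag{7}$$
The series converge in norm.

The algebra $W^*(X)$ contains $D$, and therefore every $\Pi_m(X_2)$. By (6), it contains every $g_l^{(k)}$. So $W^*(X)=M$ and $\delta_0(X)=1$.

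### 4.3. The entropy bound

Let $0<\varepsilon<1/2$, and let $k$ be the least positive integer with $\sum_{m\ge k}2^{-m^2}\le\varepsilon$. Then $k=O(\sqrt{|\log\varepsilon|})$. Fix $j\ge1$, and put $c_j=\min_{m\le j}\eta_m\zeta_m$. We will prove
$$\chi(X+\varepsilon S)\ge(n-1)\bigl[\log(2^{-k}c_j)+3\cdot16^{-j}\log\varepsilon\bigr]-1. \tag{8}$$

This proves the theorem. Indeed, divide by $|\log\varepsilon|$, let $\varepsilon\to0$, and then let $j\to\infty$. Since $\chi(X+\varepsilon S)$ is bounded above, we get $\chi(X+\varepsilon S)=o(|\log\varepsilon|)$.

By upper semicontinuity, it suffices to prove (8) for the tuple $X^L$ obtained by truncating (7) at $m\le L$, for every $L\ge j$.

**Splitting the noise.** Let $F=\{m\le L:k(m)=k\}$ and $\Pi_F=\sum_{m\in F}\Pi_m$. Take new free semicircular variables $S_{m,i}$, for $m\in F$ and $2\le i\le n$. Put
$$Z_{m,i}=\varepsilon^{-1}\eta_mY_m^{(k)}+S_{m,i},\qquad x=(V^{(k)},Z).$$
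Every $m\in F$ satisfies $m\ge k$, so $\sum_{m,i}|\varepsilon^{-1}\eta_mY_m|_\omega\le1$. Proposition 2 gives $\mathcal C(x)\le1/2$.

Define
$$\tilde S_1=S_1,\qquad\tilde S_i=\sum_{m\in F}\Pi_m(S_{m,i})+(1-\Pi_F)S_i\quad(i\ge2).$$
This is an $M$-valued semicircular system with covariance $E_M(\tilde S_ia\tilde S_{i'})=\delta_{ii'}\tau(a)$. So it is a standard semicircular family free from $M$.

The tuple $\Psi=X^L+\varepsilon\tilde S$ has coordinates
$$\begin{aligned}
\Psi_1&=V_1+\varepsilon S_1,\\
\Psi_i&=R_i+\sum_{m\le L}2^{-k}\eta_m\zeta_m\Pi_m(V_i^{(k)})+\varepsilon\sum_{m\in F}\Pi_m(Z_{m,i})+\varepsilon(1-\Pi_F)S_i .
\end{aligned} \tag{9}$$
Here $R_i$ belongs to $\mathcal B=\bigvee_{k'\ne k}M_{k'}$. Thus $\Psi$ is a polynomial in $x$, $R$, $S$ and the projections of $D_L$. The algebras $\tilde M_k=W^*(M_k,(S_{m,i}))$ and $\mathcal B$ are free over $D$.

For $l\ge L$, let $\Psi^{(l)}$ be the same polynomial evaluated in
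$$(\tilde M_k*_{D_l}\mathcal B)*W^*(S).$$
Each moment in an amalgamated free product is a finite expression in nested conditional expectations, taken within the two factors. Since $E_{D_l}\to E_D$ strongly, $\Psi^{(l)}\to\Psi$ in law.

**The matrix model.** Fix $l$, and let $N$ range over the multiples of $16^l$. Let $P^0$ be the partition of the identity into $16^l$ consecutive coordinate projections of equal rank. As $\mathcal B$ is embeddable, there are matrices $R_i^0$ with $\|R_i^0\|\le\|R_i\|$ such that $(R^0,P^0)$ converges in law to $(R,(p_{l,i})_i)$.

Take independently:

- $A\sim\nu_N$, the model of $x$ from Proposition 1;
- a Haar unitary $u$ in the commutant of $P^0$;
- a GUE $n$-tuple $G$.

Let $O$ be a unitary, depending measurably on $A_1$, that diagonalizes $A_1$ with eigenvalues in increasing order. Evaluate (9) with $A$ in place of $x$, with $OuR^0u^*O^*$ in place of $R$, with $G$ in place of $S$, and with $OP^0O^*$ in place of the $p_{l,i}$. Call the result $\Psi^N$.

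Since $V_1$ has no atoms, $(A,OP^0O^*)$ converges in law, in probability, to $(x,(p_{l,i})_i)$. Haar conjugation in the commutant of a fixed finite-dimensional algebra produces asymptotic freeness over that algebra [BDJ, §3]. Independent GUE matrices are asymptotically free from the rest.

Hence the moments of $\Psi^N$ converge in probability to those of $\Psi^{(l)}$. With probability tending to $1$, the norms of its coordinates are bounded by a constant independent of $l$.

Take this constant as the cutoff, and fix a moment neighborhood of $\Psi$. For $l$ large enough, $\Psi^N$ lies in the corresponding microstate set $\Omega_N$ with probability tending to $1$.

**Comparison with a Gaussian.** Let $\mathbb Q_N$ be the law of the same construction when $A$ has law $\gamma_N$ instead of $\nu_N$. By Proposition 1 and (1),
$$\liminf_N N^{-2}\log\mathbb Q_N(\Psi^N\in\Omega_N)\ge-1. \tag{10}$$

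Under $\mathbb Q_N$, the matrix $\Psi_1^N$ is Gaussian and has density at most $1$. Conditionally on $(A_1,G_1,u)$, the matrices $\Psi_2^N,\dots,\Psi_n^N$ are independent Gaussians, each with covariance
$$\Sigma=\varepsilon^2+\sum_{m\le L}(2^{-k}\eta_m\zeta_m)^2\,\Pi_m .$$
The eigenvalues of $\Sigma$ are deterministic. So the joint density of $\Psi^N$ is at most $(\det\Sigma)^{-(n-1)/2}$.

We have $\Sigma\ge(2^{-k}c_j)^2$ on the range of $\Theta_j$. The orthogonal complement has dimension at most $3\cdot16^{-j}N^2$, and there $\Sigma\ge\varepsilon^2$. Therefore
$$\frac1{2N^2}\log\det\Sigma\ge\log(2^{-k}c_j)+3\cdot16^{-j}\log\varepsilon .$$
Together with (10), this shows that $\limsup_NN^{-2}\log\mathrm{vol}\,\Omega_N$ is at least the right side of (8). The moment neighborhood was arbitrary, so (8) follows. ∎

## 5. Proof of Theorem B

Let $\Gamma$ be a torsion-free cocompact lattice in $Sp(2,1)$. It is non-elementary hyperbolic and residually finite, and it has property (T). Apply Proposition 2 with $n=2$.

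Choose generators $g_1,\dots,g_q$ of $\Gamma$ outside the proper subgroup $H$. Let $y$ be the $2q$-tuple of their real and imaginary parts. We show that
$$X^\lambda=(V,\lambda y)$$
has the required discontinuity for all small $\lambda>0$. We work in $\tilde M=L\Gamma*W^*(S,S')$, and put $Q=W^*(V_1,V_2)$.

**Step 1: a weak observation does not recover $y$.** Choose $\eta_0>0$ with $\sum_j|\eta_0y_j|_\omega\le1$. For $0<\eta\le\eta_0$, let $x=(V,\eta y+S')$ and $E=E_{W^*(x)}$. By (2) and Proposition 1(a),
$$\eta\|Ey_j\|\le\sum_J12^{|J|}|c(jJ)| .$$

A cumulant with exactly one entry from $y$, and all others from $V$, vanishes. This is because $y_j$ is supported outside $H$, while $V$ is supported in $H$. All other terms are homogeneous of degree at least two in $\eta$. So the right side is at most $(\eta/\eta_0)^2$.

We can therefore fix $\eta>0$ such that
$$\sum_l\|g_l-E_{W^*(V,\eta y+S')}g_l\|_2^2\ge\tfrac12 . \tag{11}$$

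**Step 2: $Q$ has trivial relative commutant in an ultrapower $\mathcal M$ of $\tilde M$.** We have $\tilde M\cong L(\Gamma*F_{2+2q})$, and $H$ is malnormal in this group. So, as an $LH$-bimodule, $L^2(\tilde M)$ is the sum of $L^2(LH)$ and infinitely many coarse bimodules. The same is true of $L^2(L(H*\mathbb Z))$.

Take Haar unitaries $a\in W^*(V_1)$ and $b\in W^*(V_2)$. In $LH_1*L(H_2*\mathbb Z)$, Barnett's inequality [Ba] states that
$$\|z-\tau(z)\|_2\le14\max\bigl(\|[z,a]\|_2,\ \|[z,b]\|_2,\ \|[z,b^2]\|_2\bigr).$$
By the bimodule isomorphism, the same inequality holds in $\tilde M$. Hence $Q'\cap\mathcal M=\mathbb C$.

**Step 3: approximate recovery is exact.** We claim there is $\theta\in(0,1/2)$ with the following property. If $\mathcal N$ is a von Neumann algebra with $Q\subset\mathcal N\subset\mathcal M$, and
$$\sum_l\|g_l-E_{\mathcal N}g_l\|_2^2\le\theta,$$
then $L\Gamma\subset\mathcal N$.

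We use the averaging argument of Christensen and Popa. Let $e$ be the Jones projection of $\mathcal N$, a unit vector in $L^2(\langle\mathcal M,e\rangle,\mathrm{Tr})$. Then
$$\|geg^*-e\|_{2,\mathrm{Tr}}^2=2\|g-E_{\mathcal N}g\|_2^2 .$$
Let $f$ be the projection of $e$ onto the $\Gamma$-invariant vectors. It lies in the closed convex hull of the conjugates of $e$, so $0\le f\le1$ and $\mathrm{Tr}f\le1$. By property (T), a sufficiently small $\theta$ ensures
$$c:=\mathrm{Tr}(fe)=\langle f\hat1,\hat1\rangle>\tfrac12 .$$

The operator $f$ commutes with the left action of $L\Gamma$ and the right action of $\mathcal N$. Both algebras contain $Q$, so $f\hat1$ is $Q$-central. Step 2 gives $f\hat1=c\hat1$.

Thus $f$ acts as $c$ on $\mathcal K=\overline{\mathrm{span}}(\Gamma\mathcal N)$, and $\dim_{\mathcal N}\mathcal K\le1/c<2$. So $\mathcal K_0=\mathcal K\ominus L^2(\mathcal N)$ is a $Q$–$\mathcal N$ bimodule of right dimension less than $1$.

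By Step 2, $\mathcal N$ is a II$_1$ factor. Hence $\mathcal K_0=\overline{\zeta\mathcal N}$, where $\zeta=\zeta p$ for a projection $p\in\mathcal N$ with $\tau(p)<1$.

The left support of $\zeta$ has trace at most $\tau(p)$. It is also the smallest projection of $\mathcal M$ that acts as the identity on $\mathcal K_0$, so it commutes with $Q$. It is therefore zero. Thus $\mathcal K_0=0$, which proves the claim.

**Step 4: the jump.** Let $N_t=W^*(V+\sqrt t\,S,\ \lambda y+\sqrt t\,S')$, and put
$$m_0(t)=\sum_i\|V_i-E_{N_t}V_i\|_2^2,\qquad m(t)=\sum_l\|g_l-E_{N_t}g_l\|_2^2 .$$
Formula (2) gives
$$\Phi^*\bigl(X^\lambda+\sqrt t\,(S,S')\bigr)=\frac{2+2q}t-\frac{m_0(t)+\lambda^2m(t)}{t^2}.$$

Adjoining a new free semicircular family to a subalgebra does not change the conditional expectation of an element of the original ambient algebra. It follows that $m_0$ and $m$ are nondecreasing. It also follows, from (11), that $m(\lambda^2/\eta^2)\ge1/2$. Finally, $m(t)\le2qt/\lambda^2$.

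Suppose the Fisher information is continuous on $(0,\infty)$ for a sequence $\lambda_s\to0$. If a sum of two nondecreasing functions is continuous, then both are continuous. So for each $s$ there is $t_s\le\lambda_s^2/\eta^2$ with $m(t_s)=\theta$.

Let $\mathcal N\subset\mathcal M$ be the ultraproduct of the corresponding algebras $N_{t_s}$. Since $t_s\to0$, it contains $Q$. Moreover,
$$\sum_l\|g_l-E_{\mathcal N}g_l\|_2^2=\theta>0 .$$
This contradicts Step 3. ∎

## 6. Proof of Theorem C

Apply Proposition 2 to $\Gamma=F_2$ with $n=5$. Let $y$ be the $4$-tuple of real and imaginary parts of the two generators. Write $V_i=F_i(y)$, where the $F_i$ are self-adjoint polynomials.

Fix $\eta>0$ with $\sum_j|\eta y_j|_\omega\le1$. Fix $L$ so large that
$$\|F_i(y+\sigma S'/L)-F_i(y)\|_2\le\sigma/20\qquad(0\le\sigma\le2).$$
For small $\varepsilon>0$, put
$$X=(V+\varepsilon S,\ Ly+\varepsilon S'),\qquad\lambda=\varepsilon\eta/L,\qquad T=I_5\oplus\lambda I_4 .$$
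Then $\chi(X)>-\infty$. Below, $C$ denotes constants independent of $\varepsilon$.

**Upper bound for $\chi^*(X)$.** For $0\le t\le1$, the tuple $X+\sqrt t\,S''$ has the law of $(V+\sigma S,\ Ly+\sigma S')$, where $\sigma^2=\varepsilon^2+t$.

For $i\le5$, test the $i$th conjugate variable against the polynomial $z_i-F_i(z_6/L,\dots,z_9/L)$. Its $i$th difference quotient is $1\otimes1$, and its value has $2$-norm at most $1.05\sigma$. By Cauchy–Schwarz,
$$\Phi^*(X+\sqrt t\,S'')\ge\frac5{(1.05\sigma)^2}\ge\frac{4.5}{\varepsilon^2+t}.$$
Integrating over $[0,1]$ gives
$$\chi^*(X)\le4.5\log\varepsilon+C. \tag{12}$$

**Lower bound for $\chi^*(TX)$.** The tuple $TX+\varepsilon S''$ has the law of $(I_5\oplus\varepsilon I_4)x$, where
$$x=\bigl(V+\sqrt2\,\varepsilon S,\ \eta y+\sqrt{1+\lambda^2}\,S'\bigr).$$
By Proposition 2, $\mathcal C(x)\le\frac12+144(10\varepsilon^2+4\lambda^2)\le1$ for small $\varepsilon$. Proposition 1(c) and the inequality $\chi\le\chi^*$ give
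$$\chi^*(TX+\varepsilon S'')\ge4\log\varepsilon-1 .$$
By (2),
$$\Phi^*(TX+\sqrt t\,S'')\le\frac5{\varepsilon^2}+\frac4{t+\lambda^2\varepsilon^2}.$$
Integrating over $[0,\varepsilon^2]$ gives
$$\chi^*(TX)\ge4\log\varepsilon+4\log\lambda-C. \tag{13}$$

Since $\log\det T=4\log\lambda$, inequalities (12) and (13) yield
$$\chi^*(TX)-\chi^*(X)-\log\det T\ge\tfrac12|\log\varepsilon|-C .$$
The right side exceeds $C_0$ for small $\varepsilon$. The last assertion of the theorem follows from
$$\chi(TX)=\chi(X)+\log\det T\le\chi^*(X)+\log\det T.\qquad∎$$

## References

[Ba] L. Barnett, *Free product von Neumann algebras of type III*, Proc. Amer. Math. Soc. 123 (1995).

[Bar] J. Barmak, *Star clusters in independence complexes of graphs*, Adv. Math. 241 (2013).

[BCG] P. Biane, M. Capitaine, A. Guionnet, *Large deviation bounds for matrix Brownian motion*, Invent. Math. 152 (2003).

[BDJ] N. Brown, K. Dykema, K. Jung, *Free entropy dimension in amalgamated free products*, Proc. London Math. Soc. 97 (2008).

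[BR] V. Bogachev, M. Röckner, *Regularity of invariant measures on finite and infinite dimensional spaces and applications*, J. Funct. Anal. 133 (1995).

[Da] Y. Dabrowski, *A free stochastic partial differential equation*, Ann. Inst. H. Poincaré Probab. Statist. 50 (2014).

[DGO] F. Dahmani, V. Guirardel, D. Osin, *Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces*, Mem. Amer. Math. Soc. 245 (2017).

[GM] A. Guionnet, É. Maurel-Segala, *Combinatorial aspects of matrix models*, ALEA 1 (2006).

[GS] A. Guionnet, D. Shlyakhtenko, *Free diffusions and matrix models with strictly convex interaction*, Geom. Funct. Anal. 18 (2009).

[Ha] B. Hayes, *1-bounded entropy and regularity problems in von Neumann algebras*, Int. Math. Res. Not. (2018).

[HU] F. Hiai, Y. Ueda, *A log-Sobolev type inequality for free entropy of two projections*, Ann. Inst. H. Poincaré Probab. Statist. 45 (2009).

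[IPP] A. Ioana, J. Peterson, S. Popa, *Amalgamated free products of weakly rigid factors and calculation of their symmetry groups*, Acta Math. 200 (2008).

[J1] K. Jung, *The free entropy dimension of hyperfinite von Neumann algebras*, Trans. Amer. Math. Soc. 355 (2003).

[J2] K. Jung, *Strongly 1-bounded von Neumann algebras*, Geom. Funct. Anal. 17 (2007).

[Je] D. Jekel, *On counterexamples to the unification of free entropy*, arXiv:2610.27243.

[JNVWY] Z. Ji, A. Natarajan, T. Vidick, J. Wright, H. Yuen, *MIP\*=RE*, arXiv:2001.04383.

[MS] I. Mineyev, D. Shlyakhtenko, *Non-microstates free entropy dimension for groups*, Geom. Funct. Anal. 15 (2005).

[NS] A. Nica, R. Speicher, *Lectures on the Combinatorics of Free Probability*, Cambridge University Press, 2006.

[O1] OpenAI, *A finite-entropy separation of microstates and nonmicrostates free entropy*, preprint, github.com/openai/math, 2026.

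[O2] OpenAI, *An isomorphism of the free group factors*, preprint, github.com/openai/math, 2026.

[Os1] D. Osin, *Acylindrically hyperbolic groups*, Trans. Amer. Math. Soc. 368 (2016).

[Os2] D. Osin, *Groups acting acylindrically on hyperbolic spaces*, arXiv:1712.00814.

[Po] S. Popa, *On a problem of R. V. Kadison on maximal abelian \*-subalgebras in factors*, Invent. Math. 65 (1981).

[Sh] J. Shen, *Type II₁ factors with a single generator*, J. Operator Theory 62 (2009).

[V2, V3, V5] D. Voiculescu, *The analogues of entropy and of Fisher's information measure in free probability theory*, II, Invent. Math. 118 (1994); III, Geom. Funct. Anal. 6 (1996); V, Invent. Math. 132 (1998).

[V] D. Voiculescu, *Free entropy*, Bull. London Math. Soc. 34 (2002); arXiv:math/0103168.
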